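\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\bf Definition}
\newtheorem{remark}[theorem]{\bf Remark}
\newtheorem{question}[theorem]{\bf Question}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Toep}{{\rm Toep}(H)}
\newcommand{\EB}{E_G^{\mathbb{B}(H)}}
\newcommand{\ET}{E^{{\rm Toep}(H)}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}

\title{Unitary Equivalence Modulo Compacts of Bounded Operators Is Not Borel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
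\maketitle

\begin{abstract}
Theorems of Weyl-von Neumann, Berg and Brown-Douglas-Fillmore classify bounded self-adjoint, normal and essentially normal operators up to unitary equivalence modulo compacts. We show that for arbitrary bounded operators, equivalently for pairs of bounded self-adjoint operators, this relation is a complete analytic set, and hence is not Borel. This is already true for operators of Toeplitz type, that is, for the invertible extensions which make up K-homology. For this class we find the exact complexity: it is that of the universal orbit equivalence relation of non-Archimedean abelian Polish groups. The relation on all bounded operators is strictly more complex. It does not admit classification by countable structures, but it is pinned, and it is incomparable both with unitary equivalence and with isomorphism of countable graphs. The main tool is a restriction on Fredholm indices which comes from Kazhdan's property (T).
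\end{abstract}

\tableofcontents

\section{Introduction}
Let $H$ be a separable infinite-dimensional Hilbert space. For $S,T\in\B(H)$ we write $S\sim T$ if $uSu^*-T$ is compact for some unitary $u$. The classification problem for this relation was solved for self-adjoint operators by Weyl and von Neumann \cite{Weyl,vN}, for normal operators by Berg \cite{Berg}, and in the following generality by Brown, Douglas and Fillmore \cite{BDF}.

\begin{theorem}[Brown-Douglas-Fillmore]\label{thm:BDF}
Suppose that $S^*S-SS^*$ and $T^*T-TT^*$ are compact. Then $S\sim T$ if and only if $\sigma_{\rm ess}(S)=\sigma_{\rm ess}(T)$ and $\ind(S-\lambda)=\ind(T-\lambda)$ for all $\lambda$ outside this set.
\end{theorem}

An arbitrary operator $T$ defines an extension, by the compacts, of the C$^*$-algebra generated by $1$ and the image $\dot T$ of $T$ in the Calkin algebra. One may therefore hope that sufficiently many spectral and index invariants classify all bounded operators. Descriptive set theory makes this hope precise. If complete invariants can be computed in a Borel way, and compared by a Borel procedure, then $\sim$ is a Borel subset of $\B(H)\times\B(H)$.

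The descriptive study of $\sim$ was begun by Ando and Matsuzawa \cite{AM}. They proved that it is smooth for bounded self-adjoint operators, and that it is not classifiable by countable structures for unbounded ones (see also \cite{AM2}). Smythe \cite{Smythe} proved that equality modulo compacts, where no unitary is allowed, is Borel but not classifiable by countable structures. The same is true of unitary equivalence, where no perturbation is allowed \cite{DingGao14,HT,KS}. Lupini \cite{Lupini} showed that the K-homology of each \emph{fixed} separable C$^*$-algebra is the quotient of a Polish space by a Borel equivalence relation.

In this paper we show that $\sim$ is nevertheless not Borel. We denote it by $\EB$, since it is the orbit equivalence relation of the Polish group $G=\K(H)\rtimes\mathcal U(H)$ acting by $(K,u)\cdot T=uTu^*+K$. We also consider operators \emph{of Toeplitz type}: compressions of a faithful representation of $C^*(1,\dot T)$ to an essentially reducing subspace (Definition \ref{def:toep}). Up to compact perturbation, these are the operators whose extension is invertible \cite{Arveson}. They include every $T$ for which $C^*(1,\dot T)$ is nuclear \cite{CE}, in particular those in Theorem \ref{thm:BDF}. We parametrize them by their dilations, and write $\ET$ for the relation induced by $\sim$. Finally, $T$ is \emph{split} if it is a compact perturbation of an operator $S$ with $C^*(1,S)\cap\K(H)=\{0\}$.

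\begin{theorem}\label{thm:main}
\begin{list}{}{}
\item[{\rm (1)}] $\EB$ and $\ET$ are complete analytic sets. So are the relation of unitary conjugacy in the Calkin algebra and the set of split operators. In particular, none of them is Borel.
\item[{\rm (2)}] $\ET$ is Borel bireducible with the universal orbit equivalence relation of non-Archimedean abelian Polish groups.
\item[{\rm (3)}] $\EB$ does not admit classification by countable structures. Hence $\ET<_B\EB$.
\item[{\rm (4)}] $\EB$ is pinned. It is incomparable under Borel reducibility both with unitary equivalence on $\B(H)$ and with isomorphism of countable graphs.
\end{list}
\end{theorem}

These statements are proved in Theorems \ref{thm:nonborel}, \ref{thm:exact}, \ref{thm:c0} and \ref{thm:pinned}. Taking real and imaginary parts, we see that the Weyl-von Neumann problem jumps from smooth to non-Borel when one bounded self-adjoint operator is replaced by two.

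The key to (1) is Proposition \ref{prop:T}. It provides classes $q_0,q_1,\dots$ in $K_0(C^*({\rm SL}_3(\Z)))$ whose possible sequences of indices against a Fredholm module are exactly the \emph{finitely supported} sequences of integers. We take infinitely many copies of this algebra and join them by partial isometries with prescribed indices. The resulting extension splits exactly when a given system of linear equations has a solution in $\Lambda=\prod_{\N}\bigoplus_{\N}\Z$, and such a system can express that a tree has an infinite branch.

Several ingredients have antecedents. Property (T) was used by Skandalis \cite{Skandalis} to obstruct nuclearity in K-theory and by Wassermann \cite{Wassermann} to construct non-invertible extensions; the proof of (3) uses Wassermann's representation. That groups such as $\Lambda$ have non-Borel orbit equivalence relations is due to Solecki \cite{Solecki}, and the hyperfiniteness theorem of Gao and Jackson was applied to their actions in \cite{DingGao17,Allison}. The upper bound in (2) is a Borel form of the description of K-homology by asymptotically commuting paths and of the associated Milnor sequence, due to Dadarlat-Willett-Wu \cite{DWW} and Willett-Yu \cite{WY}; we prove the version that we need. The proof of (4) combines Voiculescu's Theorem with Hjorth's argument \cite{Hjorth99} for groups with a complete left-invariant metric.

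\section{Preliminaries}
\subsection{Operator Theory}
Throughout, $\N=\{0,1,\dots\}$ and Hilbert spaces are separable. We identify infinite-dimensional ones with $H$ by fixed unitaries. We write $x\equiv y$ if $x-y$ is compact, $\Q(H)$ for the Calkin algebra, and $\|x\|_e=\|\dot x\|$. The Borel structure of $\B(H)$ is that of the strong operator topology. It is standard, and the algebraic operations, $\|\cdot\|$ and $\|\cdot\|_e$ are Borel.

For sequences of operators, $(S_n)\sim(T_n)$ means that a single unitary $u$ satisfies $uS_nu^*\equiv T_n$ for all $n$. For $*$-homomorphisms $\tau,\tau'\colon A\to\Q(H)$, we write $\tau\sim\tau'$ if $\tau'=\dot u\tau(\cdot)\dot u^*$ for a unitary $u$ on $H$. Representations may be degenerate unless they are called unital. A representation is \emph{ample} if it is unital and no nonzero element acts as a compact operator. For the next theorem see \cite{Voiculescu} and \cite[\S II.5]{Davidson}; the formulation by ranks is due to Hadwin.

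\begin{theorem}[Voiculescu]\label{thm:V}
Let $A$ be a separable unital C$^*$-algebra.
\begin{list}{}{}
\item[{\rm (a)}] If $\tau\colon A\to\Q(H)$ is an injective unital $*$-homomorphism and $\rho$ is a unital representation, then $\tau\oplus\dot\rho\sim\tau$.
\item[{\rm (b)}] Let $\rho,\rho'$ be unital representations with $\rank\rho(a)=\rank\rho'(a)$ for all $a$, for instance two ample ones. Then there are unitaries $u_n$ such that, for all $a$, the operators $u_n\rho(a)u_n^*-\rho'(a)$ are compact and tend to $0$ in norm.
\end{list}
\end{theorem}

Let $\sigma$ be a representation of a C$^*$-algebra $B$, and let $u$ be a unitary commuting with $\sigma(B)$ modulo compacts. The \emph{index pairing} is the homomorphism
\[\ind_u\colon K_0(B)\to\Z,\qquad \ind_u[e]=\ind\big(\sigma(e)u\sigma(e)+1-\sigma(e)\big),\]
where $\sigma$ and $u$ are amplified to matrices \cite[\S8.7]{HR}. It depends on $\sigma$ only modulo compacts, and $\ind_{uu'}=\ind_u+\ind_{u'}$.

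\begin{definition}\label{def:toep}
Let $P$ be the projection of $H\oplus H$ onto the first summand. For $R\in\B(H\oplus H)$, let $T_R\in\B(H)$ be its compression to that summand. A sequence $\mathbf R=(R_n)$ in $\B(H\oplus H)$ is a \emph{Toeplitz dilation} if every $[P,R_n]$ is compact and the $*$-homomorphism
\[C^*(1,R_0,R_1,\dots)\to\Q(H),\qquad x\mapsto\dot T_x,\]
is injective. We write $T_{\mathbf R}=(T_{R_n})_n$. Let $\Toep$ be the set of single operators $R$ with this property. The operators $T_R$ with $R\in\Toep$ are said to be \emph{of Toeplitz type}, and
\[R\,\ET R'\iff T_R\sim T_{R'}.\]
\end{definition}

Injectivity means that $\|p(R)\|=\|p(T_R)\|_e$ for every $*$-polynomial $p$ with complex rational coefficients. Hence $\Toep$ is Borel. Clearly $\ET\le_B\EB$.

For a separable unital C$^*$-algebra $\mathfrak A$, let ${\rm Sem}(\mathfrak A)$ be the compact metrizable space of nonzero C$^*$-seminorms on $\mathfrak A$, with the topology of pointwise convergence. The following lemma is standard (cf.\ \cite{FTT}).

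\begin{lemma}\label{lem:GNS}
There are unital representations $\rho_\nu$ of $\mathfrak A$ on $H$, for $\nu\in{\rm Sem}(\mathfrak A)$, such that for each $a$ the map $\nu\mapsto\rho_\nu(a)$ is Borel and $\|\rho_\nu(a)\|=\|\rho_\nu(a)\|_e=\nu(a)$.
\end{lemma}
\begin{proof}
The set of pairs $(\nu,\varphi)$, where $\varphi$ is a state with $|\varphi|\le\nu$, is compact and has nonempty sections. The Kuratowski-Ryll-Nardzewski Theorem \cite[12.13]{Kechris} gives Borel maps $\varphi_n(\nu)$ whose values are dense in each section. Take the direct sum of their GNS representations, each repeated infinitely often, and identify its space with $H$ by the Gram-Schmidt process.
\end{proof}

\subsection{Borel Equivalence Relations}\label{subsec:DST}
Our references are \cite{BK,Hjorth00,Kanovei,Kechris}. We write $E\le_BF$ if there is a Borel map $f$ with $xEy\Leftrightarrow f(x)Ff(y)$. An analytic set is \emph{complete analytic} if every analytic set is a Borel preimage of it. The set of trees on $\N$ with an infinite branch is an example.

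For a countable set $I$, let $\Z^{(I)}$ be the discrete free abelian group on $I$, and put
\[\Lambda=\prod_{k\in\N}\Z^{(\N)}.\]
An element of $\Lambda$ is an integer array $(m_{kj})$ with finite support on each \emph{level} $\{k\}\times\N$. A Polish group is \emph{non-Archimedean} if it has a neighborhood basis $G_0\supset G_1\supset\cdots$ of open subgroups, where we take $G_0$ to be the whole group. If it is also abelian, it is a quotient of $\Lambda$ by the map $m\mapsto\sum m_{kj}g_{kj}$, where $(g_{kj})_j$ is dense in $G_k$. By \cite{BK} there is a $\le_B$-largest orbit equivalence relation $E_\Lambda^\infty$ of a Borel $\Lambda$-action. It is therefore universal for all non-Archimedean abelian Polish groups. It admits classification by countable structures, because $\Lambda$ is a closed subgroup of $S_\infty$.

\begin{theorem}[Gao-Jackson \cite{GJ}]\label{thm:GJ}
The orbit equivalence relation of a Borel action of a countable abelian group is an increasing union of a sequence of Borel equivalence relations with finite classes.
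\end{theorem}

By \cite{DJK}, such a relation is Borel reducible to eventual equality on $\{0,1\}^{\N}$.

An analytic equivalence relation $E$ is \emph{pinned} if the following holds. Whenever $\mathbb P$ is a forcing notion and $\tau$ is a name for a point such that $\mathbb P\times\mathbb P$ forces $\tau_{\rm left}E\tau_{\rm right}$, there is $x$ in the ground model such that $\mathbb P$ forces $\tau Ex$. This property passes downward under $\le_B$. It fails for the relation $=^+$ on $[0,1]^{\N}$ which identifies sequences with the same range \cite[Chapter 17]{Kanovei}. Forcing is used only in \S\ref{subsec:pinned}.

\section{Coding a Sequence of Operators by One Operator}
We shall work with countably many operators at once. They can be replaced by a single one, using a matrix construction of the kind familiar from single generation problems \cite{OZ}. Let $e_{mn}$ be the matrix units of $\ell^2(\N)$, and let $V=\sum_n1\otimes e_{n+1,n}$ on $H\otimes\ell^2(\N)$. For a sequence $\mathbf T=(T_n)$ of contractions on $H$, put $\Delta(\mathbf T)=\sum_n2^{-n}T_n\otimes e_{nn}$ and
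\[\Phi(\mathbf T)=\frac16\begin{pmatrix}1&0&0\\0&2&0\\0&0&3\end{pmatrix}
+\frac i6\begin{pmatrix}{\rm Re}\,\Delta(\mathbf T)&1&1\\1&{\rm Im}\,\Delta(\mathbf T)&V\\1&V^*&0\end{pmatrix}.\]
Then $\Phi(\mathbf T)$ is a contraction, and $\Phi$ is Borel.

\begin{proposition}\label{prop:code}
{\rm (1)} For sequences of contractions, the following are equivalent: {\rm (i)} $\mathbf S\sim\mathbf T$; {\rm (ii)} $\Phi(\mathbf S)\sim\Phi(\mathbf T)$; {\rm (iii)} the images of $\Phi(\mathbf S)$ and $\Phi(\mathbf T)$ are conjugate by a unitary of the Calkin algebra.

{\rm (2)} If a sequence of contractions $\mathbf R$ is a Toeplitz dilation, then so is $\Phi(\mathbf R)$ with respect to the amplification of $P$, and its compression is $\Phi(T_{\mathbf R})$.
\end{proposition}
\begin{proof}
(1) If $u$ implements (i), its amplification implements (ii), because of the factors $2^{-n}$. Clearly (ii) implies (iii).

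Suppose that $w$ implements (iii). Comparing real parts shows that $w$ is a diagonal matrix. The $(1,2)$ and $(1,3)$ entries of the imaginary parts show that its diagonal entries coincide. A lift $W$ of this entry is unitary modulo compacts, and satisfies $WV\equiv VW$ and $W\Delta(\mathbf S)\equiv\Delta(\mathbf T)W$.

Let $J_n$ be the inclusion of $H$ as the $n$-th summand of $H\otimes\ell^2(\N)$, and put $W_0=J_0^*WJ_0$. Since $J_0J_0^*=1-VV^*$ and $J_n=V^nJ_0$, the operator $W_0$ is unitary modulo compacts and $WJ_n\equiv J_nW_0$. Hence $W_0S_n\equiv T_nW_0$ for all $n$. Moreover $W\equiv J_0W_0J_0^*+VWV^*$, so that
\[\ind W=\ind W_0+\ind W.\]
Thus $\ind W_0=0$, and $W_0$ is a compact perturbation of a unitary. This gives (i).

(2) Let $A=C^*(1,\mathbf R)$. The operator $\Phi(\mathbf R)$ belongs to $M_3(A\otimes\K+C^*(V))$, which commutes with the amplification of $P$ modulo compacts. Compression is therefore a $*$-homomorphism from this algebra to the Calkin algebra. It is injective on the corner $A\otimes e_{00}$, hence on the essential ideal $M_3(A\otimes\K)$, hence on the whole algebra. The last assertion is clear.
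\end{proof}

\section{Systems of Linear Equations over $\Lambda$}
Let $\mathcal M=(\Z^{(\N\times\N)})^{\N}$ be the Polish space of row-finite integer matrices with columns indexed by $\N\times\N$. Each $M\in\mathcal M$ defines a homomorphism $\Lambda\to\Z^{\N}$.

\begin{definition}
The equivalence relation $L$ on $\mathcal M\times\Z^{\N}$ is given by
\[(M,b)\,L\,(M',b')\iff M=M'\text{ and }b-b'\in M\Lambda.\]
\end{definition}

\begin{theorem}\label{thm:L}
{\rm (1)} The set $\{(M,b);\ b\in M\Lambda\}$ is complete analytic.

{\rm (2)} $E_\Lambda^\infty\le_BL$.
\end{theorem}

It is convenient to allow more matrices. Let $\mathcal M'$ be the Borel set of integer matrices each of whose rows is supported on finitely many levels. These also define homomorphisms $\Lambda\to\Z^{\N}$.

\begin{lemma}\label{lem:rowfinite}
There are a Borel injection $\mathcal M'\ni M\mapsto\tilde M\in\mathcal M$ and a continuous endomorphism $b\mapsto\tilde b$ of $\Z^{\N}$ such that $b\in M\Lambda\Leftrightarrow\tilde b\in\tilde M\Lambda$.
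\end{lemma}
\begin{proof}
Enumerate $\N\times\N$ as $c_0,c_1,\dots$, and consider the row-finite system
\[y_{i0}=b_i,\qquad y_{il}-y_{i,l+1}-M_{i,c_l}m_{c_l}=0\qquad(i,l\in\N)\]
in the unknown $(m,y)\in\Lambda\times\Lambda\cong\Lambda$. For fixed $i$, only finitely many terms $M_{i,c_l}m_{c_l}$ are nonzero. Since $y_{il}$ must vanish for large $l$, the second family of equations is equivalent to $y_{il}=\sum_{l'\ge l}M_{i,c_{l'}}m_{c_{l'}}$. The first family then says that $Mm=b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L}]
By Lemma \ref{lem:rowfinite} we may use matrices in $\mathcal M'$.

(1) Index the $k$-th level by $\N^{k+1}$, so that there is an unknown $m_s$ for each nonempty finite sequence $s$. To a tree $\mathfrak t$ on $\N$ associate the system
\[\sum_jm_{(j)}=1,\qquad m_s-\sum_jm_{s^\frown j}=0\ \text{ for all }s,\qquad m_s=0\ \text{ for }s\notin\mathfrak t.\]
It depends on $\mathfrak t$ in a Borel way. The indicator function of an infinite branch of $\mathfrak t$ is a solution in $\Lambda$. Conversely, the support of a solution is a nonempty subset of $\mathfrak t$ which contains an immediate successor of each of its elements. So the system is solvable exactly when $\mathfrak t$ has an infinite branch.

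(2) Let $X$ be a Borel $\Lambda$-space. By \cite[Theorem 5.2.1]{BK} we may assume that $X$ is Polish and the action is continuous. For $k\ge1$, let $\Lambda_k$ be the subgroup of arrays vanishing on the first $k$ levels. Put $\Xi_k=\Lambda/\Lambda_k=\Z^{(k\times\N)}$, and write $g|_k$ for the image of $g\in\Lambda$ in $\Xi_k$.

The countable group $\Xi_k$ acts in a Borel way on the space $X_k$ of closed $\Lambda_k$-invariant subsets of $X$, with the Effros Borel structure. The map $F_k(x)=\overline{\Lambda_k\cdot x}$ is Borel and equivariant, and $\bigcap_kF_k(x)=\{x\}$. Hence
\begin{equation}\label{eq:levels}
g\cdot x=y\iff g|_k\cdot F_k(x)=F_k(y)\ \text{ for all }k.
\end{equation}
Let $S_k(x)\subset\Xi_k$ be the stabilizer of $F_k(x)$. It is constant on orbits, since $\Lambda$ is abelian.

Apply Theorem \ref{thm:GJ} to $\Xi_k\curvearrowright X_k$, and take Borel selectors $s_{kn}\colon X_k\to X_k$ for the finite equivalence relations. Then $s_{kn}(F)$ lies in the orbit of $F$, and two points of one orbit have the same image under $s_{kn}$ for all large $n$. Choose Borel maps $\psi_{kn}\colon X\to\Xi_k$ with
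\[\psi_{kn}(x)\cdot s_{kn}(F_k(x))=F_k(x).\]
Choose also Borel maps $\varphi_k\colon X\to\{0,1\}^{\N}$ such that $\varphi_k(y)-\varphi_k(x)\in\Z^{(\N)}$ if and only if $F_k(x)$ and $F_k(y)$ lie in one orbit. Then $g|_k\cdot F_k(x)=F_k(y)$ holds if and only if
\begin{equation}\label{eq:cocycle}
\begin{gathered}
\varphi_k(y)-\varphi_k(x)\in\Z^{(\N)},\quad\text{and}\\
\psi_{kn}(y)-\psi_{kn}(x)\in g|_k+S_k(x)\ \text{ for all large }n.
\end{gathered}
\end{equation}

Put $b(x)=((\varphi_k(x))_k,(\psi_{kn}(x))_{k,n})$, and regard it as an element of $\Z^{\N}$ by listing its coordinates. On the group
\[\Lambda\times\prod_k\Z^{(\N)}\times\prod_k\bigoplus_n\Xi_k\times\prod_{k,n}\Z^{(\Xi_k)},\]
which is a copy of $\Lambda$, define
\[M_x(g,\eta,\varepsilon,t)=\Big((\eta_k)_k,\ \Big(g|_k+\varepsilon_{kn}+\sum_{a\in S_k(x)}t_{kn}(a)\,a\Big)_{k,n}\Big).\]
Each coordinate involves finitely many levels, so $M_x\in\mathcal M'$. The map $x\mapsto M_x$ is Borel and constant on orbits. By (\ref{eq:levels}) and (\ref{eq:cocycle}), $y\in\Lambda\cdot x$ if and only if $b(y)-b(x)$ is in the range of $M_x$. Thus $x\mapsto(M_x,b(x))$ is the required reduction.
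\end{proof}

\section{The Equivalence Relation $\ET$}
\subsection{Property (T) and Fredholm Indices}\label{subsec:T}
Let $\Gamma={\rm SL}_3(\Z)$, let $C^*(\Gamma)$ be its full C$^*$-algebra, and let $\Sigma$ be a finite symmetric generating set. By property (T) \cite{BHV} there is $\kappa\in(0,1)$ with the following property. For every unitary representation $\pi$, the operator $|\Sigma|^{-1}\sum_{s\in\Sigma}\pi(s)$ has spectrum in $[-1,1-\kappa]\cup\{1\}$, and its eigenspace for $1$ is the space of invariant vectors. Since $\Gamma$ is infinite and residually finite, it has pairwise inequivalent irreducible unitary representations $\pi_n$ $(n\in\N)$ of finite dimensions $d_n$. For a representation $\theta$ by compact operators, we write $\theta_*$ for the homomorphism $[e]\mapsto\rank\theta(e)$ on $K_0$.

\begin{proposition}\label{prop:T}
There are $q_j\in K_0(C^*(\Gamma))$ $(j\in\N)$ with the following properties.
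\begin{list}{}{}
\item[{\rm (1)}] If a unitary $u$ commutes modulo compacts with a representation of $C^*(\Gamma)$, then $\ind_u(q_j)=0$ for all but finitely many $j$.
\item[{\rm (2)}] For every $m\in\Z^{(\N)}$ there are finite-dimensional representations $\theta^\pm$ with $(\theta^+_*-\theta^-_*)(q_j)=m_j$ for all $j$.
\end{list}
\end{proposition}

Let $g$ be a continuous function on $[-1,1]$ which vanishes on $[-1,1-\kappa]$ and has $g(1)=1$. Put
\[h_n=\frac1{|\Sigma|}\sum_{s\in\Sigma}s\otimes\overline{\pi_n}(s),\qquad p_n=g(h_n)\in M_{d_n}(C^*(\Gamma)).\]
Then $p_n$ is a projection, and $(\pi_m)_*[p_n]=\delta_{mn}$ by Schur's lemma.

\begin{lemma}\label{lem:countable}
As $\sigma$ ranges over the representations of $C^*(\Gamma)$ and $u$ over the unitaries commuting with $\sigma$ modulo compacts, only countably many sequences $(\ind_u[p_n])_n$ occur.
\end{lemma}
\begin{proof}
Adjoin a new unit to $C^*(\Gamma)$, and fix an ample representation $\sigma_0$ of the resulting algebra. Replacing $(\sigma,u)$ by $(\sigma\oplus\sigma_0,u\oplus1)$ does not change the indices. By Theorem \ref{thm:V}(b), it therefore suffices to consider $\sigma=\sigma_0$.

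For every $n$ we have $\|[u,\sigma_0(h_n)]\|\le\max_{s\in\Sigma}\|[u,\sigma_0(s)]\|$. Approximating $g$ within $1/4$ by a polynomial, we find $\delta>0$, independent of $n$, such that
\[\max_{s\in\Sigma}\|[u,\sigma_0(s)]\|<\delta\ \Longrightarrow\ \|[u,\sigma_0(p_n)]\|<1\ \text{ for all }n.\]
In that case the compression of $u$ to the range of $\sigma_0(p_n)$ is invertible, so $\ind_u[p_n]=0$ for all $n$.

Now associate to $u$ the tuple $(u\sigma_0(s)u^*-\sigma_0(s))_{s\in\Sigma}\in\K(H)^\Sigma$. If the tuples of $u$ and $u'$ are at distance less than $\delta$, the previous paragraph applies to $u^*u'$, and so $u$ and $u'$ have the same sequence of indices. Since $\K(H)^\Sigma$ is separable, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:T}]
List the sequences of Lemma \ref{lem:countable} as $y^0,y^1,\dots$, and partition $\N$ into sets $I_j$ with $|I_j|=j+2$. The $j+1$ equations
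\[\sum_{n\in I_j}a_ny^i_n=0\qquad(0\le i\le j)\]
have a nonzero rational solution, hence an integer solution $(a_n)_{n\in I_j}$ with greatest common divisor $1$. Put $q_j=\sum_{n\in I_j}a_n[p_n]$. If $u$ gives the sequence $y^i$, then $\ind_u(q_j)=0$ for all $j\ge i$. This proves (1).

Choose integers $c_n$ with $\sum_{n\in I_j}a_nc_n=1$ for each $j$. The homomorphism $\sum_jm_j\sum_{n\in I_j}c_n(\pi_n)_*$ takes the value $m_j$ at $q_j$. Separating its positive and negative coefficients gives (2).
\end{proof}

Let $B=\bigoplus_{k\in\N}C^*(\Gamma)\otimes\K$ be the $c_0$-direct sum, and let $q_{kj}\in K_0(B)$ be the copy of $q_j$ in the $k$-th summand. Proposition \ref{prop:T} has two consequences.
\begin{list}{}{}
\item[(B1)] If a unitary $u$ commutes modulo compacts with a representation of $B$, then $(\ind_u(q_{kj}))_{k,j}\in\Lambda$.
\item[(B2)] For every $m\in\Lambda$ there are $*$-homomorphisms $\theta^\pm\colon B\to\K(H)$ with $(\theta^+_*-\theta^-_*)(q_{kj})=m_{kj}$ for all $k,j$.
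\end{list}
For (B1), restrict the representation to the corner $C^*(\Gamma)\otimes e_{00}$ of each summand. For (B2), choose $\theta_k^\pm$ for the $k$-th level of $m$, and take $\bigoplus_k\theta_k^\pm\otimes{\rm id}$ together with an infinite-dimensional zero summand.

\subsection{$\ET$ is Not Borel}
\begin{theorem}\label{thm:nonborel}
We have $L\le_B\ET$. The following are complete analytic sets: $\ET$, $\EB$, the relation on $\B(H)$ of unitary conjugacy in the Calkin algebra, and the set of split operators.
\end{theorem}

Fix a faithful representation $\sigma$ of $B$ on $H$ of infinite multiplicity. For each of the countably many $r\in\Z^{(\N\times\N)}$ we fix the following objects:
\begin{itemize}
\item nonzero projections $e_r,f_r\in B$ with $[e_r]-[f_r]=\sum_{k,j}r_{kj}q_{kj}$;
\item a partial isometry $W_r$ with initial projection $\sigma(e_r)$ and final projection $\sigma(f_r)$;
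\item a bilateral shift $U_r$ of multiplicity one on $\sigma(e_r)H\oplus\sigma(e_r)H$, for which the two summands are the two half-lines and whose compression to the first summand has index $1$.
\end{itemize}
If $r$ is the $i$-th row of a given $M\in\mathcal M$, we denote these objects by $e_i,f_i,W_i,U_i$.

Let $\mathfrak A$ be the universal unital C$^*$-algebra generated by a copy of $B$ and contractions $v_i$ $(i\in\N)$. Let $A_M$ be its quotient by the relations
\[v_i^*v_i=e_i,\qquad v_iv_i^*=f_i\qquad(i\in\N).\]
It has a character $\chi$ which vanishes on $B$ and on all $v_i$. For $a\in\mathfrak A$, the quotient norm of $a$ is an infimum of countably many continuous functions of $M$. So Lemma \ref{lem:GNS} gives ample representations $\rho_M$ of $A_M$ which depend on $M$ in a Borel way.

For $b\in\Z^{\N}$, define a unital representation $\omega_b$ of $A_M$ on $H\oplus H$ by
\[\omega_b(x)=\sigma(x)\oplus\sigma(x)\quad(x\in B),\qquad\omega_b(v_i)=(W_i\oplus W_i)U_i^{b_i},\]
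where $U_i^{b_i}$ is extended by zero. It commutes with $P$ modulo compacts, so compression gives a unital $*$-homomorphism $\tau_b\colon A_M\to\Q(H)$.

\begin{lemma}\label{lem:key}
$\tau_b\oplus\dot\rho_M\sim\tau_{b'}\oplus\dot\rho_M$ if and only if $b-b'\in M\Lambda$.
\end{lemma}
\begin{proof}
By a \emph{datum} we mean a representation $\theta$ of $B$ on $H$, together with operators $V_i=\theta(f_i)V_i\theta(e_i)$ such that $V_i^*V_i\equiv\theta(e_i)$ and $V_iV_i^*\equiv\theta(f_i)$. A datum defines a unital $*$-homomorphism $A_M\to\Q(H)$. Its \emph{index vector} lists the indices of $V_i\colon\theta(e_i)H\to\theta(f_i)H$, and is additive under direct sums. Both $\tau_b$ and $\tau_b\oplus\dot\rho_M$ come from data with index vector $b$.

($\Rightarrow$) The two sides come from data $(\theta,V_i)$ and $(\theta,V_i')$ with the same representation $\theta=\sigma\oplus\rho_M|_B$. A unitary $u$ implementing the equivalence commutes with $\theta(B)$ modulo compacts, and
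\[\big(\theta(f_i)u\theta(f_i)\big)V_i\equiv V_i'\big(\theta(e_i)u\theta(e_i)\big).\]
Taking indices gives $b_i-b_i'=\ind_u([e_i]-[f_i])$. Thus $b-b'=Mm$ with $m_{kj}=\ind_u(q_{kj})$, and $m\in\Lambda$ by (B1).

($\Leftarrow$) If a datum has index vector $0$, each $V_i$ is a compact perturbation of a unitary from $\theta(e_i)H$ onto $\theta(f_i)H$. By the universal property of $A_M$, the associated $*$-homomorphism then lifts to a unital representation. Hence, if $\tau$ and $\tau'$ come from data with the same index vector $c$, both $\tau\oplus\tau_{-c}$ and $\tau_{-c}\oplus\tau'$ lift. Two applications of Theorem \ref{thm:V}(a) give
\begin{equation}\label{eq:sameindex}
\tau\oplus\dot\rho_M\sim\tau\oplus\tau_{-c}\oplus\tau'\oplus\dot\rho_M\sim\tau'\oplus\dot\rho_M.
\end{equation}
Now let $b-b'=Mm$ with $m\in\Lambda$, and take $\theta^\pm$ from (B2). Since $\theta^\pm$ take compact values, $(\theta^\pm,V_i=0)$ are data, and both define the $*$-homomorphism $\chi(\cdot)1$. Their index vectors are $c^\pm_i=\theta_*^\pm([e_i]-[f_i])$. Thus $c^+-c^-=Mm$, that is, $b+c^-=b'+c^+$. By (\ref{eq:sameindex}),
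\[\tau_b\oplus\chi(\cdot)1\oplus\dot\rho_M\sim\tau_{b'}\oplus\chi(\cdot)1\oplus\dot\rho_M,\]
and Theorem \ref{thm:V}(a) removes the middle summands.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonborel}]
Fix a dense sequence $(x_n)$ in the unit ball of $B$ and a Borel injection $t\colon\mathcal M\to[0,1]$. Let $\mathbf R(M,b)$ be the image of the generating sequence $(t(M)1,x_0,v_0,x_1,v_1,\dots)$ under the faithful representation $\omega_b\oplus\rho_M$ of $A_M$. Compress it to the sum of the first copy of $H$ and the space of $\rho_M$. The compression defines the injective $*$-homomorphism $\tau_b\oplus\dot\rho_M$, so $\mathbf R(M,b)$ is a Toeplitz dilation.

By Proposition \ref{prop:code}(2), $R(M,b)=\Phi(\mathbf R(M,b))$ defines a Borel map into $\Toep$. Write $T(M,b)$ for the compression of $R(M,b)$. Proposition \ref{prop:code}(1) and Lemma \ref{lem:key} give
\[T(M,b)\sim T(M',b')\iff(M,b)\,L\,(M',b'),\]
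where the scalar $t(M)$ forces $M=M'$. The same equivalence holds for conjugacy in the Calkin algebra. In particular $L\le_B\ET$. All three relations are analytic. They are complete analytic by Theorem \ref{thm:L}(1), applied to the pairs with $M'=M$ and $b'=0$.

It remains to treat split operators. They form an analytic $\sim$-invariant set, since $C^*(1,S)\cap\K(H)=\{0\}$ means that $\|p(S)\|=\|p(S)\|_e$ for all $*$-polynomials $p$. By Theorem \ref{thm:V}(b), two split operators are equivalent if all $*$-polynomials in them have the same essential norms. Since $\omega_b\oplus\rho_M$ is faithful for every $b$, the numbers
\[\|p(T(M,b))\|_e=\|p(R(M,b))\|\]
do not depend on $b$. Moreover $T(M,0)$ is a direct summand of $R(M,0)$, so $\|p(T(M,0))\|=\|p(T(M,0))\|_e$, and $T(M,0)$ is split. Hence $T(M,b)$ is split if and only if $T(M,b)\sim T(M,0)$, that is, if and only if $b\in M\Lambda$.
\end{proof}

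\begin{remark}
The relation $L$ is induced by a continuous action of $\Lambda$ and is not Borel. By Sami's Theorem \cite[Theorem 7.1.1]{BK}, the subgroups $M\Lambda\subset\Z^{\N}$ therefore have Borel ranks cofinal in $\omega_1$. By Lemma \ref{lem:key} and (\ref{eq:sameindex}), the map $b\mapsto\tau_b\oplus\dot\rho_M$ embeds $\Z^{\N}/M\Lambda$ in the group of invertible extensions of $A_M$. For fixed $M$, the map $b\mapsto T(M,b)$ is continuous. So the class of the trivial extension, which is Borel for each algebra, has no countable bound on its Borel rank.
\end{remark}

\subsection{The Exact Complexity of $\ET$}
\begin{theorem}\label{thm:exact}
$\ET$ is Borel bireducible with $E_\Lambda^\infty$.
\end{theorem}

Only the upper bound is still missing. We first associate to an operator of Toeplitz type a path of unitaries, and then describe the homotopy class of this path by integer chains.

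In this subsection, $\mathfrak A$ is the universal unital C$^*$-algebra generated by one contraction. For $\nu\in{\rm Sem}(\mathfrak A)$, let $A_\nu$ be the corresponding quotient, and let $Z_\nu$ be the image of the generator under the representation $\rho_\nu$ of Lemma \ref{lem:GNS}. Let $H^\infty=\bigoplus_{\N}H$, and let $\hat Z_\nu$ be the amplification of $Z_\nu$ to $\hat H=H^\infty\oplus H^\infty$. Let $D_\nu$ be the C$^*$-algebra of operators which commute with $\hat Z_\nu$ and $\hat Z_\nu^*$ modulo compacts.

Let $\mathcal U_c$ be the group of unitaries $w\equiv1$ on $\hat H$. It is Polish in the norm topology. Put $\ell_\nu(w)=\|[w,\hat Z_\nu]\|$. For unitaries we have $\ell_\nu(ww')\le\ell_\nu(w)+\ell_\nu(w')$ and $\ell_\nu(w^*)=\ell_\nu(w)=\|[w,\hat Z_\nu^*]\|$.

\begin{definition}
A \emph{$\nu$-ray} is a continuous map $w\colon[0,\infty)\to\mathcal U_c$ with $\ell_\nu(w_t)\to0$ as $t\to\infty$. A \emph{homotopy} of $\nu$-rays is a continuous map $w\colon[0,1]\times[0,\infty)\to\mathcal U_c$ with $\sup_s\ell_\nu(w_{s,t})\to0$.
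\end{definition}

A contraction $R\in\Toep$ defines a representation of $\mathfrak A$. Let $\nu(R)$ be its seminorm. It is a Borel function of $R$ and depends only on the $\sim$-class of $T_R$.

\begin{proposition}\label{prop:ray}
One can assign in a Borel way to each contraction $R\in\Toep$ a $\nu(R)$-ray $w^R$, so that the following hold whenever $\nu(R)=\nu(R')$.
\begin{list}{}{}
\item[{\rm (1)}] If $T_R\sim T_{R'}$, then $w^R$ and $w^{R'}$ are homotopic.
\item[{\rm (2)}] If $w^R$ and $w^{R'}$ are homotopic, then $\dot T_R$ and $\dot T_{R'}$ are conjugate by a unitary of $\Q(H)$.
\end{list}
\end{proposition}
\begin{proof}
\textbf{Step 1.} \emph{Construction.} Given $\delta_n>0$ and an operator $X$, one can choose, as Borel functions of $X$, finite rank operators $0=k_0\le k_1\le\cdots\le1$ which tend strongly to $1$ and satisfy $\|[k_n,X]\|<\delta_n$. Indeed, let $Q_m$ be the projection onto the span of the first $m$ basis vectors. Then $[Q_m,X]\to0$ weakly in the Banach space of compact operators. By Mazur's Theorem we may take for $k_n$ the first suitable rational convex combination of projections $Q_m$ with indices beyond those already used.

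Apply this to $X=R$, and put $g_n=(k_{n+1}-k_n)^{1/2}$. Approximating the square root by polynomials, we may fix the $\delta_n$ in advance so that $\sum_n\|[g_n,R]\|<\infty$. Write $\nu=\nu(R)$. Theorem \ref{thm:V}(b), applied to $R\oplus Z_\nu$ and $Z_\nu$, shows that there are isometries $y_n\colon H\oplus H\to H$ with
\[\|(Z_\nu y_n-y_nR)g_n\|<2^{-n},\qquad\|(Z_\nu^*y_n-y_nR^*)g_n\|<2^{-n}.\]
These conditions are strongly open, since $g_n$ has finite rank. So we may take for $y_n$ the first solution in a fixed strongly dense sequence of isometries.

Then $y\xi=(y_ng_n\xi)_n$ is an isometry of $H\oplus H$ into the first summand of $\hat H$, with $\hat Z_\nu y\equiv yR$ and $\hat Z_\nu^*y\equiv yR^*$. Hence $P_R=yPy^*$ is a projection in $D_\nu$, and the compression of $\hat Z_\nu$ to its range is equivalent to $T_R$.

Next apply the first paragraph to $X=\hat Z_\nu$ with $\delta_n=2^{-n}$, and interpolate linearly. This gives a path $\hat k_t$ which depends only on $\nu$. Put
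\[h^R_t=(1-\hat k_t)P_R(1-\hat k_t),\qquad w^R_t=\exp(2\pi ih^R_t).\]
Since $h_t^R\equiv P_R$, we have $w^R_t\in\mathcal U_c$. Since $[P_R,\hat Z_\nu]$ is compact, $\|[h^R_t,\hat Z_\nu]\|\to0$. So $w^R$ is a $\nu$-ray.

\medskip\noindent
\textbf{Step 2.} \emph{Proof of (1).} If $uT_Ru^*\equiv T_{R'}$, then $y'(u\oplus0)y^*$ is a partial isometry in $D_\nu$ from $P_R$ to $P_{R'}$, where $y'$ is the isometry for $R'$. Each of these projections is orthogonal and equivalent to the copy of $P_{R'}$ in the second summand of $\hat H$. Two rotations therefore join $P_R$ to $P_{R'}$ by a norm-continuous path of projections $P_s\in D_\nu$. The commutators $[P_s,\hat Z_\nu]$ form a norm-compact set of compact operators. Hence $\exp(2\pi i(1-\hat k_t)P_s(1-\hat k_t))$ is a homotopy of rays.

\medskip\noindent
\textbf{Step 3.} \emph{Proof of (2).} We use the basic properties of Kasparov's groups \cite[\S\S17--19]{Blackadar}. Let $\mathcal S=C_0(0,1)$. A norm-continuous loop $z$ of unitaries in $D_\nu$, based at $1$, defines a class $[z]\in KK(A_\nu,\mathcal S)$. It is given by the operator $\left(\begin{smallmatrix}0&z^*\\z&0\end{smallmatrix}\right)$ on the graded module $\mathcal S\otimes(\hat H\oplus\hat H)$. Concatenation of loops corresponds to addition of classes.

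A projection $p\in D_\nu$ defines a class $[p]\in KK^1(A_\nu,\C)$. Its Kasparov product with the Bott generator of $KK^1(\C,\mathcal S)$ is given, up to sign, by the unitary
\[\cos\pi s+i(2p-1)\sin\pi s=e^{-\pi is}\exp(2\pi isp)\qquad(0<s<1).\]
The scalar factor does not affect the class. By Bott periodicity, there is thus an isomorphism
\[\beta\colon KK^1(A_\nu,\C)\to KK(A_\nu,\mathcal S)\quad\text{with}\quad\beta[p]=[s\mapsto\exp(2\pi isp)].\]

Let $w_{s,t}$ be a homotopy from $w^R$ to $w^{R'}$. For each $t$, let $z_t$ be the loop which runs through $s\mapsto\exp(2\pi ish^R_t)$, then through $s\mapsto w_{s,t}$, and then backwards through $s\mapsto\exp(2\pi ish_t^{R'})$. These loops are norm-continuous in $t$, and
\begin{equation}\label{eq:asymptotic}
\lim_{t\to\infty}\sup_s\|[z_t(s),a]\|=0\qquad(a\in A_\nu),
\end{equation}
where $A_\nu$ acts on $\hat H$ through $\hat Z_\nu$. Replacing the middle part of $z_0$ by the constant $1$ changes $z_0$ by an element of $\mathcal S\otimes\K(\hat H)$. Hence $[z_0]=\beta[P_R]-\beta[P_{R'}]$.

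For $0\le r\le1$, consider $\bigoplus_{n\ge0}z_{n+r}(s)$. This unitary is $*$-strongly continuous in $(r,s)$. By (\ref{eq:asymptotic}), its commutators with $A_\nu$ belong to $C([0,1],\mathcal S\otimes\K)$. It therefore defines a homotopy of Kasparov modules from $z_0\oplus\bigoplus_{n\ge1}z_n$ to $\bigoplus_{n\ge1}z_n$. So $[z_0]=0$, and $[P_R]=[P_{R'}]$.

Let $\tau,\tau'\colon A_\nu\to\Q(H)$ be the injective unital $*$-homomorphisms given by $T_R$ and $T_{R'}$. Since $KK^1(A_\nu,\C)={\rm Ext}(A_\nu)^{-1}$, there are representations $\theta,\theta'$ such that $\tau\oplus\dot\theta$ and $\tau'\oplus\dot\theta'$ are unitarily conjugate in the Calkin algebra. Cut down by the images of the unit, and absorb the unital parts of $\theta$ and $\theta'$ by Theorem \ref{thm:V}(a). It follows that $\tau$ and $\tau'$ are conjugate by a unitary of $\Q(H)$.
\end{proof}

\begin{proposition}\label{prop:chain}
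Consider pairs $(\nu,w)$, where $w$ is a $\nu$-ray. The relation ``$\nu=\nu'$, and $w$ is homotopic to $w'$'' is Borel reducible to $E_\Lambda^\infty$.
\end{proposition}
\begin{proof}
For $x,y\in\mathcal U_c$ with $\|x-y\|<1$, the \emph{segment} from $x$ to $y$ is the path $s\mapsto x\exp(s\log(x^*y))$. Fix a countable dense set $\mathcal D\subset\mathcal U_c$. A \emph{polygon} is a finite concatenation of segments with vertices in $\mathcal D$, parametrized with rational breakpoints. Enumerate $\mathcal D$ and the polygons. Let $\mathcal P$ be the free abelian group on the polygons, regarded as a group of singular $1$-chains.

A path in an open set, with endpoints in $\mathcal D$, can be uniformly approximated by polygons with the same endpoints. For a close enough approximation, the segments joining corresponding points give a homotopy inside the open set.

\medskip\noindent
\textbf{Step 1.} \emph{Replacing a ray by polygons.} Let $O_n=\{x\in\mathcal U_c;\ \ell_\nu(x)<2^{-n}\}$. Let $C_n$ be the path component of $O_n$ which contains $w_t$ for all large $t$. It is open, and $C_{n+1}\subset C_n$. Let $x_n$ be the first point of $\mathcal D\cap C_n$. The sequence $\mathbf x=(x_n)$ is a homotopy invariant of $w$.

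Choose the least integers $0\le t_0<t_1<\cdots$ with $w([t_n,\infty))\subset O_n$. Join $x_n$ to $w_{t_n}$ in $O_n$ by a path $\alpha_n$, consisting of the first suitable polygon followed by one segment. Let $c_n$ be the first polygon from $x_n$ to $x_{n+1}$ which is joined to $\alpha_n\cdot w|_{[t_n,t_{n+1}]}\cdot\alpha_{n+1}^{-1}$ by a homotopy along segments inside $O_n$.

All these choices, including that of $x_n$, are made from countable sets by conditions built from suprema of Borel functions over countable sets. So $\mathbf x$ and $c=(c_n)$ are Borel functions of $(\nu,w)$. We regard $c$ as the ray which traverses $c_n$ during $[n,n+1]$. It is homotopic to a reparametrization of $w$, and hence to $w$.

\medskip\noindent
\textbf{Step 2.} \emph{Homotopy in terms of chains.} Let $\mathcal Z_n\subset\mathcal P$ be the group of cycles supported in $C_n$, and let $\mathcal B_n\subset\mathcal Z_n$ consist of those which are singular boundaries in $C_n$. Let $c$ and $c'$ have the same $\nu$ and $\mathbf x$. We claim that they are homotopic if and only if
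\begin{equation}\label{eq:chains}
\text{there are }d_n\in\mathcal Z_n\text{ with }\ c_n'-c_n\in d_{n+1}-d_n+\mathcal B_n\ \text{ for all }n.
\end{equation}

Given a homotopy from $c$ to $c'$, choose increasing integers $m_n>n$ such that it stays in $C_n$ after time $m_n$. Consider the loop which follows $c$ from time $n$ to time $m_n$, crosses to $c'$ along the homotopy, and follows $c'$ back to time $n$. It is homologous in $C_n$ to some $d_n\in\mathcal Z_n$. The part of the homotopy between times $m_n$ and $m_{n+1}$ shows that (\ref{eq:chains}) holds.

Conversely, assume (\ref{eq:chains}). By the Hurewicz Theorem, $d_n$ is homologous in $C_n$ to a loop $\gamma_n$ at $x_n$. The loop $\gamma_n\cdot c_n'\cdot\gamma_{n+1}^{-1}\cdot c_n^{-1}$ is null-homologous in $C_n$, so it is a product of commutators in $\pi_1(C_n,x_n)$. If $\alpha,\alpha'$ are loops at $x_n$ in $C_n$, the torus $(s,s')\mapsto\alpha(s)x_n^*\alpha'(s')$ contracts their commutator inside $\{\ell_\nu<3\cdot2^{-n}\}$. So our loop bounds a square in this set. Gluing these squares along the $\gamma_n$ gives a homotopy of rays from $c$ to $c'$.

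\medskip\noindent
\textbf{Step 3.} \emph{The action.} For arbitrary $(\nu,\mathbf x)\in{\rm Sem}(\mathfrak A)\times\mathcal D^{\N}$, define $\mathcal Z_n$ and $\mathcal B_n$ using the path component of $x_n$ in $O_n$, taken to be empty if $x_n\notin O_n$.

For fixed $d\in\mathcal P$, the condition $d\in\mathcal Z_n$ is Borel in $(\nu,\mathbf x)$, since path components are detected by polygons. So is the condition $d\in\mathcal B_n$. Indeed, the singular $2$-chains in $\mathcal U_c$ with boundary $d$ and with a given list of coefficients form a separable space in the uniform metric, and being supported in $O_n$ is an open condition on them. It therefore suffices to test countably many chains, chosen independently of $\nu$.

The group $\prod_n(\Z^{(\mathcal P)}\times\Z^{(\mathcal P)})\cong\Lambda$ acts on ${\rm Sem}(\mathfrak A)\times\mathcal D^{\N}\times\mathcal P^{\N}$ as follows. An element $(a_n,a_n')_n$ fixes $(\nu,\mathbf x)$ and sends $c_n$ to
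\[c_n+d_{n+1}-d_n+\sum_{d\in\mathcal B_n}a_n'(d)\,d,\qquad\text{where }d_n=\sum_{d\in\mathcal Z_n}a_n(d)\,d.\]
This action is Borel. By Step 2, $(\nu,w)\mapsto(\nu,\mathbf x,c)$ is a reduction to its orbit equivalence relation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Theorems \ref{thm:L}(2) and \ref{thm:nonborel} give $E_\Lambda^\infty\le_B\ET$. For $R\in\Toep$, put $\lambda=(1+\|R\|)^{-1}$. This is an invariant of the class of $R$, because $\|R\|=\|T_R\|_e$. By Proposition \ref{prop:code}, the map $R\mapsto\Phi(\lambda R,\lambda1,0,0,\dots)$ reduces $\ET$ to itself. Its values are contractions, and for their compressions $\sim$ coincides with conjugacy in the Calkin algebra. Composing it with the maps of Propositions \ref{prop:ray} and \ref{prop:chain} gives $\ET\le_BE_\Lambda^\infty$.
\end{proof}

\section{The Equivalence Relation $\EB$}
\subsection{$\EB$ is Not Classifiable by Countable Structures}
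Let $E_{c_0}$ be the relation $x-y\in c_0$ on $[0,1]^{\N}$. By Hjorth's turbulence theory it does not admit classification by countable structures \cite{Hjorth00}, \cite[Lemma 6.2.2]{Kanovei}.

\begin{theorem}\label{thm:c0}
$E_{c_0}\le_B\EB$. Consequently $\EB$ does not admit classification by countable structures, and $\ET<_B\EB$.
\end{theorem}
\begin{proof}
We use the notation of \S\ref{subsec:T}. Let $\pi=\bigoplus_n\pi_n$ act on $H=\bigoplus_nH_n$, and let $P_n$ be the projection onto $H_n$. For $x\in[0,1]^{\N}$, put $Y_x=\sum_nx_nP_n$. Let $\mathbf T(x)$ be the sequence consisting of $Y_x$, the operators $\pi(s)$ $(s\in\Sigma)$, and zeros. If $x-y\in c_0$, then $Y_x\equiv Y_y$, and so $\mathbf T(x)\sim\mathbf T(y)$.

Conversely, let $u$ implement $\mathbf T(x)\sim\mathbf T(y)$. The group $\Gamma$ acts on the Hilbert-Schmidt operators $H_n\to H$ by $\xi\mapsto\pi(\gamma)\xi\pi_n(\gamma)^*$. By Schur's lemma, the invariant vectors are the multiples of $P_n$. Each $s\in\Sigma$ moves the unit vector $d_n^{-1/2}uP_n$ by at most $\|[\pi(s),u]P_n\|$. This tends to $0$, because the commutator is compact. By property (T), the distance from this vector to $\C P_n$ tends to $0$, that is, $d_n^{-1}|\Tr(P_nuP_n)|\to1$. On the other hand,
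\[|x_n-y_n|\,\frac{|\Tr(P_nuP_n)|}{d_n}=\frac{|\Tr(P_n(uY_x-Y_yu)P_n)|}{d_n}\le\|(uY_x-Y_yu)P_n\|\to0.\]
Hence $x-y\in c_0$. So $x\mapsto\Phi(\mathbf T(x))$ is a reduction. The last assertion follows from Theorem \ref{thm:exact}.
\end{proof}

\subsection{$\EB$ is Pinned}\label{subsec:pinned}
\begin{theorem}\label{thm:pinned}
$\EB$ is pinned. It is $\le_B$-incomparable with unitary equivalence on $\B(H)$, and with isomorphism of countable graphs.
\end{theorem}

Put $s_k(x)=\inf\{\|x-F\|;\ \rank F\le k\}$. Define $\iota(T)=(s_k(p(T)))_{k,p}\in\mathbb R^{\N}$, where $k\in\N$ and $p$ runs over the $*$-polynomials with complex rational coefficients. The map $\iota$ is Borel, norm-continuous and invariant under unitary conjugation. Define also the extended pseudometric
\[\delta(S,T)=\inf\{\|uSu^*-T\|;\ u\in\mathcal U(H),\ uSu^*\equiv T\}\in[0,\infty].\]

\begin{lemma}\label{lem:complete}
{\rm (1)} If $\iota(S)=\iota(T)$, then $S\sim T$.

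{\rm (2)} If $\delta(T_n,T_{n+1})<2^{-n}$ for all $n$, there is $T\sim T_0$ with $\iota(T)=\lim_n\iota(T_n)$.
\end{lemma}
\begin{proof}
(1) The operators $S,T$ have the same norm, so we may assume that they are contractions. They define two representations of the universal unital C$^*$-algebra of a contraction. By continuity, the two images of any element have the same numbers $s_k$, and hence the same rank. Apply Theorem \ref{thm:V}(b).

(2) Conjugating $T_1,T_2,\dots$ successively, we may assume that $T_{n+1}-T_n$ is compact and has norm less than $2^{-n}$. Let $T$ be the norm limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pinned}]
Suppose that $\mathbb P\times\mathbb P$ forces $\tau_{\rm left}\sim\tau_{\rm right}$. The relations $S\sim T$ and $\delta(S,T)<\varepsilon$ are analytic, and hence absolute.

Given $p\in\mathbb P$ and $\varepsilon>0$, there are $q,r\le p$ and a finite matrix $K$ with complex rational entries such that $(q,r)$ forces $\delta(\tau_{\rm left},\tau_{\rm right}+K)<\varepsilon/2$. Apply the triangle inequality to three mutually generic filters through $q$, $q$ and $r$. It follows that $(q,q)$ forces $\delta(\tau_{\rm left},\tau_{\rm right})<\varepsilon$.

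We can therefore choose conditions $p_0\ge p_1\ge\cdots$ and vectors $a_n\in\mathbb Q^n$ such that
\begin{itemize}
\item $(p_n,p_n)$ forces $\delta(\tau_{\rm left},\tau_{\rm right})<2^{-n}$;
\item $p_n$ forces that the first $n$ coordinates of $\iota(\tau)$ are within $2^{-n}$ of those of $a_n$.
\end{itemize}
The $a_n$ converge coordinatewise to a point $a\in\mathbb R^{\N}$ of the ground model. Pass to an extension containing pairwise mutually generic filters $\mathcal G_n\ni p_n$, and let $T_n$ be the value of $\tau$ under $\mathcal G_n$. Then $\delta(T_n,T_{n+1})<2^{-n}$. By Lemma \ref{lem:complete}(2), the extension contains $T\sim T_0$ with $\iota(T)=a$.

By absoluteness of analytic statements, the ground model contains an operator $S$ with $\iota(S)=a$. Lemma \ref{lem:complete}(1) gives $S\sim T_0$. So some condition forces $\tau\sim S$. By the assumption on $\tau$, every condition does. Thus $\EB$ is pinned.

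It follows that $=^+$ is not Borel reducible to $\EB$. But $=^+$ is Borel reducible to isomorphism of countable graphs. It is also reducible to unitary equivalence, by $x\mapsto{\rm diag}(x)\otimes1_H$. So neither of these relations reduces to $\EB$. In the other direction, $\EB$ does not reduce to graph isomorphism by Theorem \ref{thm:c0}. It does not reduce to unitary equivalence by Theorem \ref{thm:nonborel}, since unitary equivalence is Borel \cite{DingGao14,HT}.
\end{proof}

\section{Concluding Remarks and Questions}
Theorem \ref{thm:exact} determines the complexity of $\ET$. For $\EB$ we have obtained two lower bounds, $E_\Lambda^\infty$ and $E_{c_0}$, and the restriction that it is pinned. We have not determined its exact complexity.

\begin{question}
Is $\EB$ Borel reducible to an orbit equivalence relation of an abelian Polish group, or of a Polish group with a compatible two-sided invariant metric?
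\end{question}

The algebras $A_M$ are built from the full C$^*$-algebra of a non-amenable group, and the proof of Proposition \ref{prop:T} depends on property (T).

\begin{question}
Is the restriction of $\EB$ to the operators $T$ with $C^*(1,\dot T)$ nuclear a Borel equivalence relation?
\end{question}

Our arguments also rely on Voiculescu's Theorem, which fails in general for perturbations in a Schatten class.

\begin{question}
Let $1\le p<\infty$. Is unitary equivalence of bounded operators modulo the Schatten $p$-class Borel?
\end{question}

\begin{thebibliography}{99}
\bibitem{Allison} S. Allison, Non-Archimedean TSI Polish groups and their potential Borel complexity spectrum, arXiv:2010.05085.
\bibitem{AM} H. Ando and Y. Matsuzawa, Weyl-von Neumann theorem and Borel complexity of unitary equivalence modulo compacts of self-adjoint operators, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015); arXiv:1402.6947.
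\bibitem{AM2} H. Ando and Y. Matsuzawa, When does the Weyl-von Neumann theorem hold?, arXiv:1703.01695.
\bibitem{Arveson} W. Arveson, Notes on extensions of C$^*$-algebras, Duke Math. J. 44 (1977).
\bibitem{BK} H. Becker and A. S. Kechris, \emph{The Descriptive Set Theory of Polish Group Actions}, Cambridge Univ. Press, 1996.
\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge Univ. Press, 2008.
\bibitem{Berg} I. D. Berg, An extension of the Weyl-von Neumann theorem to normal operators, Trans. Amer. Math. Soc. 160 (1971).
\bibitem{Blackadar} B. Blackadar, \emph{K-Theory for Operator Algebras}, 2nd ed., Cambridge Univ. Press, 1998.
\bibitem{BDF} L. G. Brown, R. G. Douglas and P. A. Fillmore, Unitary equivalence modulo the compact operators and extensions of C$^*$-algebras, in: Lecture Notes in Math. 345, Springer, 1973.
\bibitem{CE} M.-D. Choi and E. G. Effros, The completely positive lifting problem for C$^*$-algebras, Ann. of Math. 104 (1976).
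\bibitem{DWW} M. Dadarlat, R. Willett and J. Wu, Localization C$^*$-algebras and K-theoretic duality, Ann. K-Theory 3 (2018).
\bibitem{Davidson} K. R. Davidson, \emph{C$^*$-Algebras by Example}, Amer. Math. Soc., 1996.
\bibitem{DingGao14} L. Ding and S. Gao, Is there a spectral theory for all bounded linear operators?, Notices Amer. Math. Soc. 61 (2014).
\bibitem{DingGao17} L. Ding and S. Gao, Non-Archimedean abelian Polish groups and their actions, Adv. Math. 307 (2017).
\bibitem{DJK} R. Dougherty, S. Jackson and A. S. Kechris, The structure of hyperfinite Borel equivalence relations, Trans. Amer. Math. Soc. 341 (1994).
\bibitem{FTT} I. Farah, A. S. Toms and A. T\"ornquist, Turbulence, orbit equivalence, and the classification of nuclear C$^*$-algebras, J. Reine Angew. Math. 688 (2014).
\bibitem{GJ} S. Gao and S. Jackson, Countable abelian group actions and hyperfinite equivalence relations, Invent. Math. 201 (2015).
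\bibitem{HR} N. Higson and J. Roe, \emph{Analytic K-Homology}, Oxford Univ. Press, 2000.
\bibitem{Hjorth99} G. Hjorth, Orbit cardinals: on the effective cardinalities arising as quotient spaces of the form $X/G$ where $G$ acts on a Polish space $X$, Israel J. Math. 111 (1999).
\bibitem{Hjorth00} G. Hjorth, \emph{Classification and Orbit Equivalence Relations}, Amer. Math. Soc., 2000.
\bibitem{HT} G. Hjorth and A. T\"ornquist, The conjugacy relation on unitary representations, Math. Res. Lett. 19 (2012).
\bibitem{Kanovei} V. Kanovei, \emph{Borel Equivalence Relations: Structure and Classification}, Amer. Math. Soc., 2008.
\bibitem{Kechris} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.
\bibitem{KS} A. S. Kechris and N. E. Sofronidis, A strong generic ergodicity property of unitary and self-adjoint operators, Ergodic Theory Dynam. Systems 21 (2001).
\bibitem{Lupini} M. Lupini, Definable K-homology of separable C$^*$-algebras, arXiv:2008.13344.
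\bibitem{vN} J. von Neumann, \emph{Charakterisierung des Spektrums eines Integraloperators}, Hermann, Paris, 1935.
\bibitem{OZ} C. L. Olsen and W. R. Zame, Some C$^*$-algebras with a single generator, Trans. Amer. Math. Soc. 215 (1976).
\bibitem{Skandalis} G. Skandalis, Une notion de nucl\'earit\'e en K-th\'eorie (d'apr\`es J. Cuntz), K-Theory 1 (1988).
\bibitem{Smythe} I. B. Smythe, Borel equivalence relations in the space of bounded operators, Fund. Math. 237 (2017).
\bibitem{Solecki} S. Solecki, Equivalence relations induced by actions of Polish groups, Trans. Amer. Math. Soc. 347 (1995).
\bibitem{Voiculescu} D. Voiculescu, A non-commutative Weyl-von Neumann theorem, Rev. Roumaine Math. Pures Appl. 21 (1976).
\bibitem{Wassermann} S. Wassermann, C$^*$-algebras associated with groups with Kazhdan's property T, Ann. of Math. 134 (1991).
\bibitem{Weyl} H. Weyl, \"Uber beschr\"ankte quadratische Formen, deren Differenz vollstetig ist, Rend. Circ. Mat. Palermo 27 (1909).
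\bibitem{WY} R. Willett and G. Yu, Controlled KK-theory, and a Milnor exact sequence, arXiv:2011.10906.
\end{thebibliography}
\end{document}
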